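\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\start}{\triangleright}
\newcommand{\fin}{\triangleleft}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Monotilings of fixed size in a fixed group]{Undecidability of translational monotilings\\ of fixed size in a fixed group}
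\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greenfeld and Tao proved that translational monotilings of periodic subsets of $\Z^2\times G_0$ are undecidable when the finite Abelian group $G_0$ is part of the input. Recently, Demaine and Langerman, adapting an encoding of OpenAI, obtained undecidability in $\Z^3$. In both reductions the finite group and the number of points of the tile grow with the instance. We show that neither has to grow: there is one cyclic group $\Z/Q\Z$ and one number $N$ such that it is undecidable whether an $N$-point set tiles $\Z^2\times\Z/Q\Z$. It is also undecidable whether such a set tiles periodically, even if it is known to tile. This answers two questions of Greenfeld and Tao. Both problems are likewise undecidable for sets of one fixed cardinality in $\Z^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

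Wang \cite{wang} asked for an algorithm that decides whether a finite collection of squares with colored edges can tile the plane with matching colors. Berger \cite{Ber} showed that there is none. Gurevich and Koryakov \cite{GK} then showed that no algorithm even separates the collections that tile periodically from those that do not tile at all. Much of the later work asks how small the input can be made before undecidability disappears. For tilings by translations the number of tiles has now been brought down to one. This paper concerns the two parameters that remain: the ambient group, and the number of points of that one tile.

\subsection{Translational monotilings}
Let $G$ be a finitely generated Abelian group. For a finite set $F\subset G$ and sets $A,E\subset G$, the equation $A\oplus F=E$ means that the translates $a+F$, $a\in A$, partition $E$. We say that $F$ \emph{tiles} $G$ if $A\oplus F=G$ for some $A$, and we call $A$ a \emph{tiling}. The tiling is \emph{periodic} if $A$ is invariant under a subgroup of finite index.

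The sets that fail to tile $G$ are recursively enumerable (r.e.), by compactness. The sets that tile periodically are r.e.\ too, since one can search through the finite quotients of $G$.

\subsection{Undecidability and periodicity}
Every tile of $\Z^2$ tiles periodically, so that tiling $\Z^2$ is decidable (Bhattacharya \cite{BH}; see also \cite{GT21}). The same is true in every $\Z^d$ for tiles whose cardinality is a prime or $4$ (Szegedy \cite{Sze}), or twice a prime or $9$ (Tan and Zhang \cite{TZ}).

Greenfeld and Tao \cite{GT24} found a tile in high dimension that has no periodic tiling. In \cite{GT25} they proved that no algorithm decides, given a finite Abelian group $G_0$, a set $E\subset G_0$ and a finite set $F\subset\Z^2\times G_0$, whether $F$ tiles $\Z^2\times E$. They asked whether $G_0$ can be fixed, and whether the existence of a periodic tiling is decidable \cite[Questions 7.1 and 7.2]{GT25}.

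In 2026, OpenAI \cite{OAI} found a way to encode the Sudoku puzzles of \cite{GT25} with $G_0$ cyclic and $E=G_0$, and so obtained a tile of $\Z^3$ with no periodic tiling. Demaine and Langerman \cite{DL} adapted this encoding and proved that tiling $\Z^3$ by one connected tile is undecidable. As far as we know, this is the strongest earlier result. Their reduction passes through a group $\Z^2\times\Z/m\Z$ in which $m$ depends on the instance, and the cardinality of their tile is unbounded. The underlying puzzles have no periodic solutions. So their theorem leaves both questions open.

\subsection{Results}
On any group $\Z^2\times G_0$, let $\sh$ be the shear $\sh(x,y,g)\coloneqq(x-y,y,g)$. Our undecidable instances consist of two fixed pieces, one of which is sheared $n$ times.

\begin{theorem}[Undecidability in a fixed group]\label{main}
There are integers $Q,N\geq1$ and finite sets $F',F''\subset\Z^2\times\Z/Q\Z$ such that the sets
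\[ F_n\coloneqq F'\cup\sh^n(F''),\qquad n\in\N, \]
all have exactly $N$ elements, and the following statements hold.
\begin{itemize}
\item[(i)] The set of $n$ for which $F_n$ does not tile $\Z^2\times\Z/Q\Z$ is r.e.-complete. In particular it is undecidable.
\item[(ii)] The set of $n$ for which $F_n$ tiles $\Z^2\times\Z/Q\Z$ periodically is r.e.-complete. No algorithm decides it, even if the algorithm only has to answer when $F_n$ tiles.
\item[(iii)] No decidable set contains the set in (ii) and is disjoint from the set in (i).
\end{itemize}
\end{theorem}

Part (i) answers \cite[Question 7.1]{GT25} affirmatively, and part (ii) answers \cite[Question 7.2]{GT25} negatively.

\begin{corollary}[Undecidability for a fixed cardinality in $\Z^d$]\label{cor}
Let $d\geq3$. There is a computable sequence of subsets of $\Z^d$, each with exactly $125N$ elements, for which (i), (ii) and (iii) hold with $\Z^d$ in place of $\Z^2\times\Z/Q\Z$.
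\end{corollary}

\begin{remark}
Unlike the tiles of \cite{DL}, these tiles cannot all be connected, because up to translation there are only finitely many connected sets of a given cardinality. The constants $Q$ and $N$ can be computed from a universal Turing machine. They are enormous, and we have not tried to reduce them.
\end{remark}

\begin{remark}
A tile of $\Z^2$ of fixed cardinality has a tiling whose period is polynomial in its diameter \cite{GT21}. By Corollary \ref{cor}, for the sets of $125N$ points that tile $\Z^3$ periodically, no computable function of the diameter bounds the least period.
\end{remark}

\subsection{The scope of the argument}
As in \cite{GT25}, we pass from a domino problem to a Sudoku puzzle, and from the puzzle to a tile. The two coordinates of the domino board are the valuations of an integer at two primes, an idea that goes back to Aanderaa and Lewis \cite{AL}. In the known encodings of puzzles as tiles, the finite group grows with the digit set of the puzzle. We therefore need a single puzzle, and some other place to put the input. Two new features of the puzzle give the theorem.

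\begin{itemize}
\item \emph{The input is a slope.} A solution consists of four functions, evaluated at $x$, $y$, $-x-y$ and $x+ny$. The first three carry the computation of a fixed machine. When $n=5^k$, the fourth compares valuation $0$ in $y$ with valuation $k$ in $x$, and this forces the input of the machine to be $k$. Changing $n$ only shears part of the tile.
\item \emph{The hierarchy can stop.} The $p$-adic structure may end after finitely many scales, but only if the machine accepts. This produces periodic tilings. It is an arithmetic counterpart of the idea of \cite{GK}.
\end{itemize}

Section \ref{s:dom} describes the domino problem, and Section \ref{s:sud} reduces Theorem \ref{main} to two statements about puzzles. The first is proved in Sections \ref{s:padic} and \ref{s:dec}. The second is proved in Section \ref{s:enc}, by a variant of the cyclic encoding of \cite{OAI}; the devices taken from there are listed at the start of that section. Section \ref{s:Zd} proves Corollary \ref{cor}. Apart from standard facts about Turing machines, the proofs are self-contained.

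\subsection{Notation}
We write $\N=\{0,1,\dots\}$, and $[0,T]$ for an interval of integers. The standard basis vectors are $e_1,e_2,\dots$. The $p$-adic valuation is $\nu_p$, with $\nu_p(0)=\infty$. A bar denotes reduction from $\Z/p^2\Z$ to $\Z/p\Z$. Throughout,
\[ p_1\coloneqq5,\qquad p_2\coloneqq29. \]

\section{Domino functions with borders}\label{s:dom}

By a \emph{machine} we mean a deterministic Turing machine with one tape, indexed by $\N$. Its head starts at cell $0$ and moves by at most one cell in each step. It has an accepting state and a rejecting state, and once it enters either of them its configuration never changes. The input $k\geq1$ is written as a start mark in cell $0$, the letter $1$ in cells $1,\dots,k-1$, and an end mark $\fin$ in cell $k$. The other cells hold the blank $\square$.

The \emph{content} of a cell is its letter, together with the state if the head is there. Let $\start$ be the initial content of cell $0$, and give a fictitious cell $-1$ the permanent content $\#$. Let $\Gamma$ be the finite set of contents, and let $c_k(i,t)$ be the content of cell $i$ at time $t$ on input $k$. There is a map $\varphi\colon\Gamma^3\to\Gamma$, independent of $k$, with $\varphi(\square,\square,\square)=\square$ and
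\begin{equation}\label{rec}
c_k(i,t+1)=\varphi\big(c_k(i-1,t),c_k(i,t),c_k(i+1,t)\big)\qquad(i,t\geq0).
\end{equation}

A \emph{pip} is a triple $(a,b,c)\in\Gamma^3$ whose \emph{center} $b$ does not carry the rejecting state. Let $\cW$ be the set of pips. Let $\cR_1\subset\cW^2$ consist of the pairs of the form $((a,b,c),(b,c,d))$. Let $\cR_2\subset\cW^2$ consist of the pairs $(w,w')$ in which the center of $w'$ is $\varphi(w)$. We also use four sets of border pips:
\begin{itemize}
\item $\cW_1^-$ (left) is defined by $a=\#$;
\item $\cW_1^+$ (right) is defined by $b=c=\square$;
\item $\cW_2^-$ (bottom) is defined by requiring $(a,b)$ to be one of $(\#,\start)$, $(\start,1)$, $(\start,\fin)$, $(1,1)$, $(1,\fin)$, $(\fin,\square)$, $(\square,\square)$;
\item $\cW_2^+$ (top) is defined by requiring $b$ to carry either no state or the accepting state.
\end{itemize}

\begin{definition}[Domino function]\label{d:dom}
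A \emph{domino function of depth $S$ with input $k$} is a map $\cT\colon[0,T_1]\times[0,T_2]\to\cW$, where $1\leq T_1,T_2\leq S$, with the following properties for $l=1,2$.
\begin{itemize}
\item[(a)] $(\cT(s),\cT(s+e_l))\in\cR_l$ whenever both points lie in the domain.
\item[(b)] $\cT(s)\in\cW_l^-$ if $s_l=0$, and $\cT(s)\in\cW_l^+$ if $s_l=T_l<S$.
\item[(c)] For $i\leq\min(k,T_1)$, the center of $\cT(i,0)$ is not $\fin$ if $i<k$, and is neither $\start$ nor $1$ if $i=k$.
\end{itemize}
\end{definition}

\begin{lemma}[Domino functions follow the machine]\label{l:dom}
Let $\cT$ be as above, and let $0\leq t\leq T_2$ satisfy $2t+k<S$. On input $k$, the machine is not in the rejecting state at time $t$. If $t=T_2$, it is in the accepting state at time $t$.
\end{lemma}

\begin{proof}
Let $b(i,t')$ be the center of $\cT(i,t')$, and put $b(-1,t')\coloneqq\#$. By (b), $b(0,0)=\start$. Suppose that $i<k$ and $b(i,0)\in\{\start,1\}$. Then $\cT(i,0)\notin\cW_1^+$, so $i<T_1$. By (a) and (b) we have $b(i+1,0)\in\{1,\fin\}$, and (c) decides which. By induction, $b(i,0)=c_k(i,0)$ for $i\leq k$. The later centers in the bottom row are blank, by the definition of $\cW_2^-$.

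By (a) and the left border, $b$ obeys the recursion \eqref{rec} for $0\leq i<T_1$. If $T_1=S$, it follows that $b(i,t)=c_k(i,t)$ for $i\leq S-t$. If $T_1<S$, put $b(i,t')\coloneqq\square$ for $i>T_1$. The right border then shows that $b$ obeys \eqref{rec} for all $i\geq0$, so $b(i,t)=c_k(i,t)$ for all $i$.

At time $t$ the head is in a cell $i\leq t\leq S-t$. In both cases the content of that cell is therefore the center of a pip in row $t$, so the state is not rejecting. If $t=T_2$, then $T_2<S$, so this pip lies in $\cW_2^+$ and the state is accepting.
\end{proof}

\section{Sudoku puzzles with four directions}\label{s:sud}

Given an integer $n$, define linear forms in $z=(x,y)\in\Z^2$ by
\[ \ell_1(z)\coloneqq x,\qquad \ell_2(z)\coloneqq y,\qquad \ell_3(z)\coloneqq-x-y,\qquad \ell_4(z)\coloneqq x+ny. \]

\begin{definition}[Sudoku puzzle]
A \emph{puzzle} consists of non-empty finite digit sets $\Sigma_1,\dots,\Sigma_4$, a rule $\cS\subset\Sigma_1\times\dots\times\Sigma_4$, and maps $\tau_l\colon\Sigma_1\to\Z/p_l\Z$ for $l=1,2$. A \emph{solution of slope $n$} is a quadruple of functions $\theta_j\colon\Z\to\Sigma_j$ such that
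\[ \big(\theta_1(\ell_1(z)),\dots,\theta_4(\ell_4(z))\big)\in\cS\quad\text{for all }z\in\Z^2, \]
and such that neither $\tau_1\circ\theta_1$ nor $\tau_2\circ\theta_1$ is constant. The solution is \emph{standard} if $\tau_l(\theta_1(x))=x\bmod p_l$ for all $x$ and $l$. It is \emph{periodic} if all four functions are periodic.
\end{definition}

For $z_0\in\Z^2$, the functions $\theta_j(\cdot+\ell_j(z_0))$ form another solution, which we call a \emph{translate} of the first. Theorem \ref{main} rests on the next two results.

\begin{theorem}[Encoding a machine as a puzzle]\label{t:A}
For every machine there is a puzzle with the following properties for all $k\geq1$.
\begin{itemize}
\item[(i)] If the machine does not reject $k$, there is a standard solution of slope $5^k$. If it accepts $k$, there is a periodic standard solution of slope $5^k$.
\item[(ii)] If there is a solution of slope $5^k$, the machine does not reject $k$. If there is a periodic one, the machine accepts $k$.
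\end{itemize}
\end{theorem}

\begin{theorem}[Encoding a puzzle as a sheared tile]\label{t:B}
For every puzzle there are $Q\geq1$ and finite sets $F',F''\subset\Z^2\times\Z/Q\Z$ such that, for every $n$, the sets $F'$ and $\sh^n(F'')$ are disjoint and their union $F_n$ has the following properties.
\begin{itemize}
\item[(i)] If there is a standard solution of slope $n$, then $F_n$ tiles. If there is a periodic standard solution of slope $n$, then $F_n$ tiles periodically.
\item[(ii)] If $F_n$ tiles, there is a solution of slope $n$. If $F_n$ tiles periodically, there is a periodic one.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Number all programs without input by the positive integers, in a standard way. Take the machine that simulates program $k$, accepts if the output is $0$, rejects if the output is $1$, and otherwise runs forever. The set of accepted inputs and the set of rejected inputs are both r.e.-complete, and no decidable set separates them; see \cite{Rog}. By Theorems \ref{t:A} and \ref{t:B},
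\begin{align*}
F_{5^k}\text{ tiles periodically}&\iff k\text{ is accepted},\\
F_{5^k}\text{ does not tile}&\iff k\text{ is rejected}.
\end{align*}
This gives (i), (iii) and the first assertion of (ii). Finally, given any program, compute the number $k$ of a program that runs it and outputs $0$ if it halts. Then $F_{5^k}$ always tiles, and it tiles periodically exactly when the given program halts. This gives the second assertion of (ii).
\end{proof}

\section{A terminating $p$-adic rule}\label{s:padic}

In this section $p\geq5$ is a prime. A \emph{triple} is an element $(x_1,x_2,x_3)\in\Z^3$ with $x_1+x_2+x_3=0$. The triples are exactly the values of $(\ell_1,\ell_2,\ell_3)$. The intended digit of an integer records its residue modulo $p^2$ and the residue modulo $p^2$ of its part prime to $p$. The second entry is replaced by $0$ once the valuation is large enough.

\begin{definition}[The $p$-adic rule]
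Let $\cD_p$ be the set of pairs $(r,d)\in(\Z/p^2\Z)^2$ such that $d$ is a unit or zero, and $d=r$ whenever $r$ is a unit. Three elements $(r_i,d_i)\in\cD_p$ \emph{obey the $p$-adic rule} if the following hold for every ordering of the indices $1,2,3$.
\begin{itemize}
\item[(P1)] $r_1+r_2+r_3=0$.
\item[(P2)] If $d_1,d_2,d_3$ are units and $\bar d_1+\bar d_2+\bar d_3=0$, then $d_1+d_2+d_3=0$.
\item[(P3)] If $d_1,d_2$ are units and $d_1+d_2=pu$ with $u\in(\Z/p\Z)^\times$, then $\bar d_3\in\{-u,-\bar d_1,-\bar d_2,0\}$.
\item[(P4)] If $d_3=0$, then $\bar d_1+\bar d_2=0$.
\end{itemize}
We call $(d_1,d_2,d_3)$ \emph{flat} if its entries are all zero, or are all units and sum to zero. We call it a \emph{step} if $d_1,d_2$ satisfy the hypothesis of (P3) and $\bar d_3\notin\{-\bar d_1,-\bar d_2\}$.
\end{definition}

\begin{lemma}[The intended digits]\label{l:model}
Let $1\leq T\leq\infty$ and $\nu(x)\coloneqq\min(\nu_p(x),T)$. Put $r(x)\coloneqq x\bmod p^2$. Put $d(x)\coloneqq x/p^{\nu(x)}\bmod p^2$ if $\nu(x)<T$, and $d(x)\coloneqq0$ otherwise. For every triple, the pairs $(r(x_i),d(x_i))$ obey the $p$-adic rule. If $(d(x_i))_i$ is flat, then $\nu(x_1)=\nu(x_2)=\nu(x_3)$. If it is a step, then $\nu(x_1)=\nu(x_2)=\nu(x_3)-1<\infty$.
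\end{lemma}

\begin{proof}
Write $d_i=d(x_i)$. Membership in $\cD_p$ and (P1) are clear. For every ordering of the indices,
\begin{equation}\label{ultra}
\nu(x_1)<\nu(x_2)\quad\Longrightarrow\quad \bar d_3=-\bar d_1.
\end{equation}

Under the hypothesis of (P2), no two of the $\bar d_i$ cancel. By \eqref{ultra} the three $\nu(x_i)$ then have a common value $s<T$, and we may divide $x_1+x_2+x_3=0$ by $p^s$. This proves (P2) and the assertion about flat digits.

Under the hypothesis of (P3), if $\nu(x_1)\neq\nu(x_2)$, then $\bar d_3\in\{-\bar d_1,-\bar d_2\}$ by \eqref{ultra}. If both equal $s$, then $x_3\equiv-p^{s+1}u\pmod{p^{s+2}}$. Hence $\nu(x_3)=s+1$ and $\bar d_3\in\{-u,0\}$. This proves (P3) and the assertion about steps.

If $d_3=0$, then either $d_1=d_2=0$, or one of $\nu(x_1),\nu(x_2)$ is smaller than $\nu(x_3)$. In the second case \eqref{ultra} gives (P4).
\end{proof}

\subsection{The structure theorem}
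We now show that all solutions of the rule look like these. Call a triple \emph{prime to $q$} if each of its entries is coprime to $q$.

\begin{lemma}[Three functions]\label{l:three}
Let $q$ be a product of primes that are all at least $5$, and let $f_1,f_2,f_3$ be functions on the integers coprime to $q$.
\begin{itemize}
\item[(i)] If $f_1(x_1)=f_2(x_2)=f_3(x_3)$ for all triples prime to $q$, then all three functions equal the same constant.
\item[(ii)] Suppose that the $f_i$ take values in $\Z/p^2\Z$ and that $\sum_if_i(x_i)=0$ for all triples prime to $q$. Then $f_i(x)=cx+b_i$ for some $c,b_1,b_2,b_3$ with $\sum_ib_i=0$.
\end{itemize}
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, we can always find an integer that avoids four given classes modulo each prime factor of $q$.

(i) Given $x,x'$, choose $y$ with $y$, $x+y$, $x'+y$ coprime to $q$. Then $f_1(x)=f_2(y)=f_1(x')$. The other two functions are treated in the same way, and the three constants agree.

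(ii) Suppose that $x,x+h,x',x'+h$ are coprime to $q$. Choose $y$ with $y$, $y-h$, $x+y$, $x'+y$ coprime to $q$. Comparing the triples that begin with $(x,y)$ and $(x+h,y-h)$, and doing the same for $x'$, we get
\[ f_1(x+h)-f_1(x)=f_2(y)-f_2(y-h)=f_1(x'+h)-f_1(x'). \]
So this difference depends only on $h$. It is additive in $h$, as one sees by choosing $x$ with $x$, $x+h$, $x+h+h'$ coprime to $q$. Hence $f_1(x)=cx+b_1$. By symmetry $f_2$ and $f_3$ are affine as well, and the displayed identity shows that the slopes agree. Evaluating on one triple gives $\sum_ib_i=0$.
\end{proof}

\begin{theorem}[Structure theorem]\label{t:struct}
Let $(r_i,d_i)\colon\Z\to\cD_p$, $i=1,2,3$, be functions whose values on every triple obey the $p$-adic rule, and suppose that $\bar r_1$ is not constant. Let $S\geq1$. Then there are a triple $(a_1,a_2,a_3)$, an element $c\in(\Z/p\Z)^\times$ and an integer $1\leq T^*\leq S+1$ such that the following hold for $i=1,2,3$ after the $i$-th function is replaced by its translate $x\mapsto(r_i,d_i)(x+a_i)$.
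\begin{itemize}
\item[(i)] $\bar r_i(x)=cx$ for all $x$.
\item[(ii)] Every scale $0\leq s<T^*$ is \emph{regular}. This means that there is $c_s\in\Z/p^2\Z$, independent of $i$, with $\bar c_s=c$ and $d_i(p^sx)=c_sx$ for all $x$ coprime to $p$.
\item[(iii)] If $T^*\leq S$, then $d_i$ vanishes on $p^{T^*}\Z$.
\end{itemize}
The same holds for every triple congruent to $(a_1,a_2,a_3)$ modulo $p^{S+2}$.
\end{theorem}

\begin{proof}
Translating by a triple preserves the hypotheses. If the triple is divisible by $p^{s+2}$, the translation also preserves (i), the regularity of the scales $0,\dots,s$, and vanishing on $p^{s'}\Z$ for $s'\leq s$. In particular, the last assertion follows from the others.

By (P1) and Lemma \ref{l:three}(ii) with $q=1$, we have $r_i(x)=c_0x+b_i$ with $\sum_ib_i=0$. Since $\bar r_1$ is not constant, $c_0$ is a unit. After a translation we may assume that all $b_i$ vanish. Put $c\coloneqq\bar c_0$. Then (i) holds, and scale $0$ is regular by the definition of $\cD_p$.

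Suppose that the scales $0,\dots,s$ are regular, where $s<S$, and put $g_i(x)\coloneqq d_i(p^{s+1}x)$. Let $x$ be coprime to $p$, and let $j\in\{1,2\}$. On the triple $(p^sj,\,-p^s(px+j),\,p^{s+1}x)$, the first two digits are $c_sj$ and $-c_s(px+j)$. So (P3) gives $\bar g_3(x)\in\{cx,-cj,cj,0\}$. The sets $\{\pm c\}$ and $\{\pm2c\}$ are disjoint because $p\geq5$. Using both values of $j$, and then symmetry in the indices, we obtain
\begin{equation}\label{dich}
\bar g_i(x)\in\{cx,0\}\qquad\text{for }i=1,2,3\text{ and }x\text{ coprime to }p.
\end{equation}

Take a triple prime to $p$ with $g_3(x_3)=0$. By (P4), $\bar g_1(x_1)+\bar g_2(x_2)=0$. Since $cx_1+cx_2\neq0$, \eqref{dich} forces one of these two terms to vanish, and hence both. The same holds with the indices permuted. We apply Lemma \ref{l:three}(i) to the indicator functions of the zero sets of the $g_i$, and find that there are two cases.

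\emph{Case 1: every $g_i$ vanishes at every integer coprime to $p$.} For $x\in p\Z$, rule (P4) on the triple $p^{s+1}(1,-1-x,x)$ gives $g_3(x)=0$. By symmetry all the $g_i$ vanish identically, and we are done with $T^*\coloneqq s+1$.

\emph{Case 2: $\bar g_i(x)=cx$ for all $i$ and all $x$ coprime to $p$.} By (P2), $\sum_ig_i(x_i)=0$ on all triples prime to $p$. By Lemma \ref{l:three}(ii), $g_i(x)=c_{s+1}x+b_i'$ for $x$ coprime to $p$, with $\sum_ib_i'=0$. Reducing modulo $p$ at $x=1,2$ gives $\bar c_{s+1}=c$ and $\bar b_i'=0$. Choose a triple $(a_i')$ with $c_{s+1}a_i'+b_i'=0$. Its entries are multiples of $p$. Translating by $(p^{s+1}a_i')$ therefore makes scale $s+1$ regular and preserves everything proved so far.

If Case 1 never occurs, we reach $s=S$ and take $T^*\coloneqq S+1$.
\end{proof}

\section{From a machine to a decorated Sudoku puzzle}\label{s:dec}

We now prove Theorem \ref{t:A}. Fix a machine, with the notation of Section \ref{s:dom}.

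\begin{definition}[The decorated puzzle]
Let $\Sigma_1=\Sigma_2=\Sigma_3\coloneqq\cD_{p_1}\times\cD_{p_2}\times\cW$ and $\Sigma_4\coloneqq\Z/5\Z$. Write an element of $\Sigma_i$, $i\leq3$, as $((r_{1,i},d_{1,i}),(r_{2,i},d_{2,i}),w_i)$, and an element of $\Sigma_4$ as $\eta$. Put $\mathbf d_l\coloneqq(d_{l,1},d_{l,2},d_{l,3})$. The map $\tau_l$ returns $\bar r_{l,1}$. The rule $\cS$ consists of the following conditions, for $l=1,2$.
\begin{itemize}
\item[(S1)] The pairs $(r_{l,i},d_{l,i})$, $i=1,2,3$, obey the $p_l$-adic rule.
\item[(S2)] If $\mathbf d_1$ and $\mathbf d_2$ are flat, then $w_1=w_2=w_3$.
\item[(S3)] If $\mathbf d_l$ is a step and $\mathbf d_{3-l}$ is flat, then $(w_1,w_3)\in\cR_l$.
\item[(S4)] If $r_{l,1}$ is a unit, then $w_1\in\cW_l^-$. If $d_{l,1}=0$, then $w_1\in\cW_l^+$.
\item[(S5)] Suppose that $r_{2,1}$ is a unit. If the center of $w_1$ is $\start$ or $1$, then $\eta=\bar d_{1,1}$. If the center is $\fin$, then $\eta=\bar d_{1,1}+\bar r_{1,2}$.
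\end{itemize}
\end{definition}

The puzzle does not depend on $k$. From now on $n=5^k$.

\begin{proof}[Proof of Theorem \ref{t:A}(i)]
If the machine accepts $k$ at time $t_0$, let $T\coloneqq\max(k,t_0)+1$. If it never halts, let $T\coloneqq\infty$. Define
\[ \cT(i,t)\coloneqq(c_k(i-1,t),c_k(i,t),c_k(i+1,t)),\qquad \cT(\infty,\infty)\coloneqq(\square,\square,\square). \]
These are pips, and adjacent values satisfy $\cR_1$ and $\cR_2$. Moreover $\cT(s)\in\cW_l^-$ if $s_l=0$, and $\cT(s)\in\cW_l^+$ if $s_l=T$.

Let $\nu^{(l)},r^{(l)},d^{(l)}$ be the functions of Lemma \ref{l:model} for the prime $p_l$ and this $T$. For $i\leq3$ put
\[ \theta_i(x)\coloneqq\Big((r^{(1)}(x),d^{(1)}(x)),\ (r^{(2)}(x),d^{(2)}(x)),\ \cT\big(\nu^{(1)}(x),\nu^{(2)}(x)\big)\Big). \]
When $T=\infty$, the two valuations are both finite or both infinite, so this is well defined. Let $\theta_4(x)$ be $x/n\bmod5$ if $n\mid x$, and $\bar d^{(1)}(x)$ otherwise.

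Conditions (S1)--(S4) follow from Lemma \ref{l:model}. For (S5), let $x$ be coprime to $29$, so that the center of $w_1$ is $c_k(\nu^{(1)}(x),0)$. Recall that $T>k$. If the center is $\start$ or $1$, then $\nu_5(x)<k$, and $\theta_4(x+ny)=\bar d^{(1)}(x)$. If it is $\fin$, then $\nu_5(x)=k$, and $\theta_4(x+ny)=x/n+y=\bar d^{(1)}(x)+\bar r^{(1)}(y)$ in $\Z/5\Z$.

We have found a standard solution. If $T$ is finite, it has period $(p_1p_2)^{T+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}(ii)]
Take a solution of slope $n$ and an integer $S\geq1$. We regard $r_{l,i}$, $d_{l,i}$ and $w_i$ as the components of $\theta_i$. Apply Theorem \ref{t:struct} for both primes. By its last assertion and the Chinese remainder theorem, one translate of the solution satisfies its conclusions for both primes, with terminal scales $T_1^*,T_2^*$. We pass to this translate and put $T_l\coloneqq\min(T_l^*,S)$. We shall extract a domino function of depth $S$ with input $k$.

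For $s\in[0,T_1]\times[0,T_2]$, let $m_s\coloneqq p_1^{s_1}p_2^{s_2}$, and let $X_s$ be the set of products of $m_s$ with an integer coprime to $p_1p_2$. For each $l$, either the scale $s_l$ is regular for $p_l$, or all the $d_{l,i}$ vanish on $X_s$. So $\mathbf d_1$ and $\mathbf d_2$ are flat on every triple with entries in $X_s$. By (S2) and Lemma \ref{l:three}(i), the functions $w_1,w_2,w_3$ take a single common value on $X_s$. Call it $\cT(s)$. We check the three conditions of Definition \ref{d:dom}.

(a) Suppose that $s$ and $s+e_l$ lie in the rectangle, and write $p=p_l$. Consider the triple
\[ (2m_s,\ (p-2)m_s,\ -pm_s)\in X_s\times X_s\times X_{s+e_l}. \]
On it $\mathbf d_{3-l}$ is flat. The scale $s_l$ is regular for $p$, so for some $u\in(\Z/p\Z)^\times$ we have
\[ \bar d_{l,1}=2u,\qquad \bar d_{l,2}=-2u,\qquad d_{l,1}+d_{l,2}=pu,\qquad \bar d_{l,3}\in\{-u,0\}. \]
Hence $\mathbf d_l$ is a step, and (S3) gives $(\cT(s),\cT(s+e_l))\in\cR_l$.

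(b) If $s_l=0$, then $r_{l,1}$ is a unit on $X_s$. If $s_l=T_l<S$, then $s_l=T_l^*$, so $d_{l,1}$ vanishes on $X_s$. In both cases (S4) applies.

(c) Let $c\in(\Z/5\Z)^\times$ be the constant of Theorem \ref{t:struct} for the prime $5$, and let $i\leq\min(k,T_1)$. Suppose that the center of $\cT(i,0)$ is not blank. By (S4), $d_{1,1}$ does not vanish on $X_{(i,0)}$, so the scale $i$ is regular for $5$. Also $r_{2,1}$ is a unit on $X_{(i,0)}$, so (S5) applies there.

Suppose that $i<k$ and the center is $\fin$. The points $(5^i,29)$ and $(5^i+29n,0)$ have the same value of $\ell_4$. Their first coordinates lie in $X_{(i,0)}$, and $\bar d_{1,1}=c$ at both. So (S5) gives $c+29c=c$ in $\Z/5\Z$, which is false.

Suppose that $i=k$ and the center is $\start$ or $1$. The points $(n,1)$ and $(2n,0)$ have the same value of $\ell_4$, and their first coordinates lie in $X_{(k,0)}$. So (S5) gives $c=2c$, which is false.

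Thus $\cT$ is a domino function of depth $S$ with input $k$. If the machine rejected $k$ at time $t_0$, we could take $S\coloneqq2t_0+k+1$ and $t\coloneqq\min(t_0,T_2)$, and Lemma \ref{l:dom} would give a contradiction.

Finally, suppose that $\theta_1$ has period $P\geq1$. Let $s\coloneqq\nu_{29}(P)$, and take $S\coloneqq2s+k+1$. Choose $x$ such that $x$ and $x'\coloneqq x+P/29^s$ are both coprime to $29$. Then $d_{2,1}(29^sx)=d_{2,1}(29^sx')$, although $x\not\equiv x'\pmod{29}$. So the scale $s$ is not regular for $29$, and $T_2\leq T_2^*\leq s$. Lemma \ref{l:dom} with $t=T_2$ shows that the machine accepts $k$.
\end{proof}

\section{From Sudoku puzzles to monotiling problems}\label{s:enc}

In this section we prove Theorem \ref{t:B}. Reading tiling equations as functional equations for a graph, and merging several equations into one, are techniques of Greenfeld and Tao \cite{GT23,GT24}. The means of doing this with a cyclic finite group are due to OpenAI \cite[Sections 3--6]{OAI}. They are: representing a digit by the dependence of a function on one input coordinate; the cycle test; the list of shifts with multiplicities $0,1,2$ that underlies Lemma \ref{l:motion}; and the use of seeds to force non-constancy. Demaine and Langerman \cite{DL} adapted these to puzzles with two primes.

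We need to know exactly how the tile depends on $n$, so we give a full proof. Our version uses one tile for each cycle test, and one lemma for both the digits and the seeds.

\subsection{The group}
Regard $\Sigma_1,\dots,\Sigma_4$ as disjoint sets. We use six indices $j$. The first four belong to the functions $\theta_j$. The last two, the seeds, belong to the primes $p_1,p_2$. Put
\[ (a_5,b_5,R_5)\coloneqq(2,3,5),\qquad (a_6,b_6,R_6)\coloneqq(7,11,29). \]
For $j\leq4$ choose primes $a_j,b_j$, and for each $\sigma\in\Sigma_j$ choose a prime $r_\sigma>a_jb_j$. We take all these primes distinct from each other and from the six primes above. Put $R_j\coloneqq\prod_{\sigma\in\Sigma_j}r_\sigma$ for $j\leq4$. For all six indices put
\[ H_j\coloneqq\Z/a_j\Z\times\Z/b_j\Z,\qquad B_j\coloneqq\Z/R_j\Z, \]
and let $\delta_j\coloneqq(1,0)$ and $\delta_j'\coloneqq(0,1)$ in $H_j$.

For $\sigma\in\Sigma_j$, the number $r_\sigma$ is a sum of copies of $a_j$ and $b_j$. So there is a permutation $\rho_\sigma$ of $\Z/r_\sigma\Z$ whose cycles all have length $a_j$ or $b_j$. Choose $f_\sigma\colon\Z/r_\sigma\Z\to H_j$ with
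\begin{equation}\label{cyc}
f_\sigma(\rho_\sigma(i))-f_\sigma(i)=\begin{cases}\delta_j&\text{on cycles of length }a_j,\\ \delta_j'&\text{on cycles of length }b_j.\end{cases}
\end{equation}
Since $5=2+3$ and $29=7+11+11$, for $j=5,6$ we can choose a permutation $\rho_j$ of $B_j$ and a map $f_j\colon B_j\to H_j$ with the same properties.

The group
\[ G_1\coloneqq\prod_{j=1}^6H_j\times\prod_{j=1}^4\Z/R_j^2\Z\times B_5\times B_6 \]
is cyclic, being a product of cyclic groups of pairwise coprime orders. Put $G\coloneqq\Z^2\times G_1$. For $j\leq4$, identify $B_j$ with the subgroup $R_j\Z/R_j^2\Z$. Then $V\coloneqq\prod_{j=1}^6(H_j\times B_j)$ is a subgroup of $G$, with quotient
\[ X\coloneqq\Z^2\times K,\qquad K\coloneqq\prod_{j=1}^4\Z/R_j\Z=\prod_\sigma\Z/r_\sigma\Z. \]
We view $\Z^2$ and $K$ as subgroups of $X$. Let $\epsilon_\sigma$ and $\epsilon_j$ be the elements $1$ of the factors $\Z/r_\sigma\Z$ and $\Z/R_j\Z$ of $K$.

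Lift $u=(z,\kappa)\in X$ to $\hat u\in G$ by using the least non-negative representative of $\kappa_j$ in $\Z/R_j^2\Z$, and $0$ in the other finite factors. For $u,g\in X$, the carry $\widehat{u+g}-\hat u-\hat g$ lies in $B_1\times\dots\times B_4$, and it vanishes if $g\in\Z^2$.

The equation $A\oplus V=G$ holds exactly when $A$ is the \emph{graph} $\{\hat u+\Phi(u):u\in X\}$ of a function $\Phi\colon X\to V$. We denote the components of $\Phi$ by $\alpha_j\colon X\to H_j$ and $\beta_j\colon X\to B_j$.

\subsection{A library of tests}

\begin{lemma}[Functional equations are tiling equations]\label{l:fe}
Let $V'$ be the product of some of the twelve factors of $V$, and $V''$ the product of the others. Let $\Phi'$ be the $V'$-component of $\Phi$, and let $L\subset X\times V'$ have $|V'|$ elements. Assume that $g\in\Z^2$ for all $(g,h)\in L$, or that $V'$ has none of the factors $B_1,\dots,B_4$. Put
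\[ F_L\coloneqq\{-\hat g+h+h'':(g,h)\in L,\ h''\in V''\}. \]
Then the graph $A$ of $\Phi$ satisfies $A\oplus F_L=G$ if and only if, for every $u\in X$, the map $(g,h)\mapsto\Phi'(u+g)+h$ is a bijection from $L$ to $V'$.
\end{lemma}

\begin{proof}
The cosets $-\hat g+h+V''$ are distinct. Such a coset reaches the fiber $\hat u+V$ only from the point of $A$ above $u+g$. By our assumption the carry lies in $V''$, so the coset then covers exactly $\hat u+\Phi'(u+g)+h+V''$.
\end{proof}

We refer to this condition on $\Phi$ as the \emph{test} $L$. For instance, let $\psi$ be one of $\alpha_1,\dots,\alpha_6,\beta_5,\beta_6$, with value group $V'$, and let $g\in X$. The test $\{(g,0)\}\cup\{(0,h):h\neq0\}$ says that $\psi(u+g)=\psi(u)$ for all $u$, that is, that $\psi$ is \emph{invariant} under $g$.

\begin{lemma}[Cycle test]\label{l:cycle}
Let $\psi_1,\dots,\psi_m$, $m\geq2$, be distinct components among $\alpha_1,\dots,\alpha_6,\beta_5,\beta_6$, and let $g_1,\dots,g_m\in X$. There is a test with the following property. If each $\psi_i$ is invariant under every $g_{i'}$ with $i'\neq i$, then the test holds if and only if for every $u\in X$ there is an $i$ with $\psi_i(u+g_i)=\psi_i(u)$.
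\end{lemma}

\begin{proof}
Read the indices modulo $m$, and let $V'$ be the product of the value groups. For $h\in V'$, let $g(h)$ be the sum of those $g_i$ for which $h_{i+1}=0$. Take $L\coloneqq\{(g(h),h):h\in V'\}$.

Fix $u$, and put $\omega_i\coloneqq\psi_i(u+g_i)-\psi_i(u)$. By the invariances, the test at $u$ asks that
\[ h\mapsto\big(\psi_i(u)+h_i+\omega_i1_{h_{i+1}=0}\big)_{i} \]
be a bijection of $V'$. If no $\omega_i$ vanishes, then $0$ and $(\omega_i)_i$ have the same image. If $\omega_i=0$ for some $i$, then the image determines $h_i$, then $h_{i-1}$, and so on around the cycle.
\end{proof}

\begin{lemma}[Motion test]\label{l:motion}
Fix $1\leq j\leq6$. Let $\Omega\subset\Z^2$ have $R_j$ elements, and let $v\in\Z^2$ satisfy $\Omega\cap(\Omega+v)=\emptyset$. There is a test, whose shifts lie in $\Omega+\{0,\pm v\}$, that is equivalent to the following two conditions together.
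\begin{itemize}
\item[(a)] For every $u\in X$, the map $w\mapsto\beta_j(u+w)$ is a bijection from $\Omega$ to $B_j$.
\item[(b)] For $c\in B_j$, put $\gamma_c(u)\coloneqq\alpha_j(u+w)$, where $w\in\Omega$ satisfies $\beta_j(u+w)=c$. Then for all $u$ and $c$ there is $\delta\in\{\delta_j,\delta_j'\}$ such that $\gamma_c(u+mv)=\gamma_c(u)+m\delta$ for all $m\in\Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $V'\coloneqq H_j\times B_j$. Let $L$ consist of the following elements, for each $w\in\Omega$:
\[ (w,(h,0))\ \text{ for }h\in H_j\setminus\{\delta_j,\delta_j'\};\qquad (w+v,(0,0));\qquad (w-v,(\delta_j+\delta_j',0)). \]
They are distinct, and there are $|V'|$ of them.

Suppose that the test holds. At a point $u$, the elements of the first kind belonging to $w$ cover $|H_j|-2$ points of $H_j\times\{\beta_j(u+w)\}$. Since $|H_j|\geq6$, two different $w$ cannot give the same value of $\beta_j$. This proves (a).

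Now assume (a). In $H_j\times\{c\}$, the elements of the first kind cover every point except two. So the test says exactly that, for all $u$ and $c$,
\[ \{\gamma_c(u+v),\ \gamma_c(u-v)+\delta_j+\delta_j'\}=\{\gamma_c(u)+\delta_j,\ \gamma_c(u)+\delta_j'\}. \]
Equivalently, $\gamma_c(u+v)-\gamma_c(u)$ and $\gamma_c(u)-\gamma_c(u-v)$ are equal and lie in $\{\delta_j,\delta_j'\}$. This is (b).
\end{proof}

\subsection{Programming the puzzle}
Put
\[ v_1=v_5=v_6\coloneqq(0,1),\qquad v_2\coloneqq(1,0),\qquad v_3\coloneqq(-1,1),\qquad v_4\coloneqq(-n,1). \]
For $j\leq4$, the vector $v_j$ generates the kernel of $\ell_j$. Let $\Omega_j\coloneqq\{ia_jb_jv_j:0\leq i<R_j\}$ for $j\leq4$, and $\Omega_j\coloneqq\{(i,0):0\leq i<R_j\}$ for $j=5,6$. We impose the equation $A\oplus V=G$, together with the following finite list of tests.
\begin{itemize}
\item[(E1)] For $j\leq4$, the function $\alpha_j$ is invariant under $v_j-\epsilon_j$, and under $\epsilon_\sigma$ for every $\sigma\notin\Sigma_j$. For $j=5,6$, the function $\alpha_j$ is invariant under $v_1$, and $\beta_j$ is invariant under every $\epsilon_\sigma$.
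\item[(E2)] For each $j\leq6$, the motion test for $\Omega_j$ and $v_j$.
\item[(E3)] For each $(\sigma_1,\dots,\sigma_4)\notin\cS$, the cycle test for $\alpha_1,\dots,\alpha_4$ with the shifts $\epsilon_{\sigma_1},\dots,\epsilon_{\sigma_4}$.
\item[(E4)] For $l=1,2$ and $\sigma\in\Sigma_1$, the cycle test for $\alpha_1,\beta_{4+l}$ with the shifts $\epsilon_\sigma$ and $\lambda R_1v_1$. Here $\lambda$ is the length of the cycle of $\rho_{4+l}$ that contains $\tau_l(\sigma)$.
\end{itemize}
The invariances required by Lemma \ref{l:cycle} follow from (E1). For (E4), note that $R_1(v_1-\epsilon_1)=R_1v_1$.

Assume (E1). Call $\sigma\in\Sigma_j$ \emph{active at} $x\in\Z$ if
\[ \alpha_j(z,\kappa+\epsilon_\sigma)\neq\alpha_j(z,\kappa) \]
for some $\kappa\in K$ and some $z$ with $\ell_j(z)=x$. By (E1), only the component $\kappa_j$ matters, and $\alpha_j(z+v_j,\kappa)=\alpha_j(z,\kappa+\epsilon_j)$. So an active digit has a witness $\kappa_j$ at every $z$ on that line. The four components $\kappa_j$ can be chosen independently. Hence (E3) and (E4) say the following.
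\begin{itemize}
\item[(E3$'$)] If $z\in\Z^2$ and $\sigma_j$ is active at $\ell_j(z)$ for $j=1,\dots,4$, then $(\sigma_1,\dots,\sigma_4)\in\cS$.
\item[(E4$'$)] If $\sigma\in\Sigma_1$ is active at $x$, then $\beta_{4+l}$ is invariant under $\lambda R_1v_1$ above the line $\ell_1=x$, with $\lambda$ as in (E4).
\end{itemize}

\begin{lemma}[From solutions to graphs]\label{l:compl}
A standard solution of slope $n$ gives a graph satisfying (E1)--(E4). The graph is periodic if the solution is.
\end{lemma}

\begin{proof}
For $z=(x,y)$, let $\mu_j(z)\coloneqq y$ if $j\neq2$, and $\mu_2(z)\coloneqq x$. Thus $\mu_j(v_j)=1$. For each $j$ and each $u=(z,\kappa)$ we specify an element $i\in\Z/R_j\Z$, a permutation $\rho$ and a map $f$.
\begin{itemize}
\item For $j\leq4$, let $\sigma\coloneqq\theta_j(\ell_j(z))$ and $i\coloneqq\mu_j(z)+\kappa_j$. Let $\rho$ act as $\rho_\sigma$ on the factor $\Z/r_\sigma\Z$ of $\Z/R_j\Z$, and trivially on the other factors. Let $f$ be $f_\sigma$ applied to that factor.
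\item For $j=5,6$, let $i\coloneqq x\bmod R_j$, $\rho\coloneqq\rho_j$ and $f\coloneqq f_j$.
\end{itemize}
Define
\[ \alpha_j(u)\coloneqq f(i),\qquad \beta_j(u)\coloneqq\rho^{-\mu_j(z)}(i). \]

Condition (E1) is immediate. When $u$ is replaced by $u+w$, with $w$ running over $\Omega_j$, the element $i$ runs over $\Z/R_j\Z$. The maps $f$ and $\rho^{-\mu_j(z)}$ do not change, because $\mu_j(w)$ is a multiple of $a_jb_j$. This gives part (a) of the motion test, and it shows that $\gamma_c(u)=f(\rho^{\mu_j(z)}(c))$. Part (b) now follows from \eqref{cyc}.

No digit of $\Sigma_j$ other than $\theta_j(x)$ is active at $x$, so (E3$'$) holds. If $\sigma\in\Sigma_1$ is active at $x$, then $\tau_l(\sigma)=x\bmod p_l$, because the solution is standard. So $y\mapsto\rho_{4+l}^{-y}(x\bmod p_l)$ has period $\lambda$, and (E4$'$) holds.

If the $\theta_j$ are periodic, the formulas show that $\Phi$ is invariant under a finite-index subgroup of $\Z^2$. The graph is then periodic.
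\end{proof}

\begin{lemma}[From graphs to solutions]\label{l:sound}
A graph satisfying (E1)--(E4) gives a solution of slope $n$. The solution is periodic if the graph is.
\end{lemma}

\begin{proof}
Let $j\leq4$, and suppose that no digit of $\Sigma_j$ is active at $x$. By (E1), $\alpha_j$ is then constant on $\{\ell_j=x\}\times K$. This set is preserved by $v_j$ and by $\Omega_j$, so the functions $\gamma_c$ are constant on it. That contradicts part (b) of the motion test.

We may therefore define $\theta_j(x)$ to be the first digit active at $x$, in a fixed ordering of $\Sigma_j$. The rule $\cS$ holds by (E3$'$). If the graph is periodic, then $\Phi$ is invariant under $P\Z^2$ for some $P\geq1$. Each $\ell_j$ is surjective, so each $\theta_j$ then has period $P$.

It remains to exclude the possibility that $\tau_l\circ\theta_1$ is constant. Suppose that it is, and let $j=4+l$. By (E4$'$), $\beta_j$ is invariant under $\lambda R_1v_1$ everywhere, for a single $\lambda\in\{a_j,b_j\}$. So is $\alpha_j$, by (E1), and hence so is every $\gamma_c$. Thus every increment $\delta$ in the motion test satisfies $\lambda R_1\delta=0$. Since $R_1$ is coprime to $a_jb_j$, all these increments equal the one element of $\{\delta_j,\delta_j'\}$ that has order $\lambda$.

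Now consider the multiset
\[ \{\gamma_c(u):c\in B_j\}=\{\alpha_j(u+w):w\in\Omega_j\}. \]
Replacing $u$ by $u+v_1$ translates the left-hand side by $\delta$, and by (E1) it leaves the right-hand side unchanged. So this multiset of $p_l$ elements is a union of cosets of a subgroup of order $\lambda$. This is impossible, because $\lambda$ does not divide $p_l$.
\end{proof}

\subsection{Merging the equations}
Let $F^{(1)},\dots,F^{(m)}\subset G$ be the tile $V$ and the tiles $F_L$ of all our tests. The group $G$ and the number $m$ do not depend on $n$. Only two of the tiles do: the one for the invariance of $\alpha_4$ under $v_4-\epsilon_4$, and the one for the motion test with $j=4$. In these two, every point has $\Z^2$-coordinate $sv_4=(-sn,s)$ for some integer $s$, and neither $s$ nor the $G_1$-coordinate depends on $n$. So each of them is the image under $\sh^n$ of the corresponding tile for $n=0$.

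Choose a prime $Q'$ not dividing $|G_1|$, and a partition of $\Z/Q'\Z$ into sets $E_1,\dots,E_m$ with $E_i-E_i=\Z/Q'\Z$ for every $i$. A uniformly random partition works when $Q'$ is large. Indeed, each non-zero $h$ is the difference of $(Q'-1)/2$ disjoint pairs, so the probability of failure is at most $mQ'(1-m^{-2})^{(Q'-1)/2}$. Put
\[ F_n\coloneqq\bigcup_{i=1}^mF^{(i)}\times E_i\subset G\times\Z/Q'\Z\cong\Z^2\times\Z/Q\Z,\qquad Q\coloneqq|G_1|\,Q'. \]
Since the $E_i$ are disjoint, $F_n$ is a disjoint union $F'\cup\sh^n(F'')$, where $F'$ and $F''$ do not depend on $n$.

If $A\oplus F^{(i)}=G$ for all $i$, then $A\times\{0\}$ is a tiling by $F_n$.

Conversely, let $\tilde A$ be a tiling by $F_n$, and fix $g\in G$. Each pair $((a,h),f)\in\tilde A\times F^{(i)}$ with $a+f=g$ covers the set $\{g\}\times(h+E_i)$. Any two translates of $E_i$ meet, so for each $i$ there is at most one such pair. The fiber above $g$ has $\sum_i|E_i|$ points, so for each $i$ there is exactly one. It follows that $\tilde A$ projects injectively to a set $A\subset G$ with $A\oplus F^{(i)}=G$ for all $i$.

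Both constructions preserve periodicity. Together with Lemmas \ref{l:compl} and \ref{l:sound}, this proves Theorem \ref{t:B}, and hence Theorem \ref{main}. \qed

\section{Passing to $\Z^d$}\label{s:Zd}

Tiling problems in a quotient of $\Z^3$ can be lifted to $\Z^3$ by means of rigid pieces with bumps and dents; see \cite[Section 9]{GT23}, \cite{MSS} and \cite{OAI}. We give a version of this construction that controls the cardinality.

\begin{lemma}[Lifting a tile]\label{l:lift}
From a non-empty finite set $F\subset\Z^2\times\Z/Q\Z$ one can compute a set $F^*\subset\Z^3$ with $|F^*|=125|F|$ such that $F^*$ tiles if and only if $F$ does, and $F^*$ tiles periodically if and only if $F$ does.
\end{lemma}

\begin{proof}
Translate $F$ so that it contains $0$, and let $\tilde F\subset\Z^2\times[0,Q-1]$ be its lift. In the cube $C\coloneqq[0,4]^3$ mark the interior points
\[ h_1\coloneqq(1,3,3),\quad h_2\coloneqq(3,1,3),\quad h_3\coloneqq(3,3,1),\quad D\coloneqq\{(2,2,2),(3,2,2)\}. \]
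Obtain $P_0$ from $C$ by moving each $h_j$ to $h_j+5e_j$. Obtain $P_1$ from $P_0$ by moving $D$ to $D+5Qe_3$. Both sets are complete residue systems modulo $5\Z^3$. Put
\[ F^*\coloneqq P_1\cup\bigcup_{f\in\tilde F\setminus\{0\}}(5f+P_0). \]
The union is disjoint, because $Qe_3\notin\tilde F$.

Let $A'\subset\Z^3$. Looking at each residue class separately, we see that $5A'\oplus F^*=\Z^3$ if and only if
\[ A'\oplus\tilde F=\Z^3\qquad\text{and}\qquad A'\oplus\big((\tilde F\setminus\{0\})\cup\{Qe_3\}\big)=\Z^3. \]
Given the first equation, the second says that $A'+Qe_3=A'$. So the two equations say that $A'$ is the preimage of a tiling by $F$. It remains to show that every tiling by $F^*$ lies in a single coset of $5\Z^3$.

Such a tiling partitions $\Z^3$ into \emph{pieces}, which are translates $a+P_0$ or $a+P_1$. Each piece contains the boundary of its cube $a+C$. Two translates of $C$ that meet have a common boundary point, so distinct pieces have disjoint cubes.

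The hole $a+h_i$ of a piece at $a$ must therefore be filled by a moved point of another piece, say at $a'$. This point does not come from $D$, since both $a+h_i+e_1$ and $a+h_i-e_1$ belong to the piece at $a$. So $a+h_i=a'+h_j+5e_j$ for some $j$. If $j\neq i$, then every coordinate of $a-a'$ has absolute value at most $3$, and the two cubes meet. Hence $j=i$ and $a'=a-5e_i$.

The set of positions of pieces is thus closed under subtracting $5e_1$, $5e_2$ and $5e_3$. By such subtractions, any two positions can be moved until their cubes meet, and then they must coincide. So all positions are congruent modulo $5\Z^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $d=3$, use the sets $F_n^*$. For $d>3$, use $F_n^*\times\{0\}$. A tiling $A$ of $\Z^3$ gives the tiling $A\times\Z^{d-3}$, and a tiling of $\Z^d$ restricts to a tiling of $\Z^3\times\{0\}$. Both operations preserve periodicity.
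\end{proof}

\section{Further discussion and open problems}

\subsection{The smallest group}
Theorem \ref{main} fails for the trivial finite factor, by \cite{BH}. Our construction uses a separate prime factor of $Q$ for every digit of the puzzle, so it cannot reach small groups.

\begin{question}
For which finite Abelian groups $G_0$ is it decidable whether a finite set tiles $\Z^2\times G_0$? Is it decidable whenever $G_0$ has prime order?
\end{question}

\subsection{The smallest cardinality}
By Corollary \ref{cor}, there is a least cardinality for which tiling $\Z^3$ is undecidable. By \cite{Sze,TZ} it is at least $8$, and if it is not $8$ then it is at least $12$. Our upper bound $125N$ is very far from this.

\begin{question}
What is the least $N_0$ such that it is undecidable whether a set of $N_0$ points tiles $\Z^3$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AL} S. Aanderaa and H. Lewis, \emph{Linear sampling and the $\forall\exists\forall$ case of the decision problem}, J. Symbolic Logic 39 (1974), 519--548.

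\bibitem{Ber} R. Berger, \emph{The undecidability of the domino problem}, Mem. Amer. Math. Soc. 66 (1966).

\bibitem{BH} S. Bhattacharya, \emph{Periodicity and decidability of tilings of $\Z^2$}, Amer. J. Math. 142 (2020), 255--266.

\bibitem{DL} E. D. Demaine and S. Langerman, \emph{Tiling 3D space by (translates of) a single polycube is undecidable}, arXiv:2610.12392 (2026).

\bibitem{GT21} R. Greenfeld and T. Tao, \emph{The structure of translational tilings in $\Z^d$}, Discrete Anal. (2021), Paper No. 16.

\bibitem{GT23} R. Greenfeld and T. Tao, \emph{Undecidable translational tilings with only two tiles, or one nonabelian tile}, Discrete Comput. Geom. 70 (2023), 1652--1706.

\bibitem{GT24} R. Greenfeld and T. Tao, \emph{A counterexample to the periodic tiling conjecture}, Ann. of Math. 200 (2024), 301--363.

\bibitem{GT25} R. Greenfeld and T. Tao, \emph{Undecidability of translational monotilings}, J. Eur. Math. Soc. (2025), DOI 10.4171/JEMS/1673. Numbering follows arXiv:2309.09504.

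\bibitem{GK} Yu. Gurevich and I. Koryakov, \emph{Remarks on Berger's paper on the domino problem}, Siberian Math. J. 13 (1972), 319--321.

\bibitem{MSS} T. Meyerovitch, S. Sanadhya and Y. Solomon, \emph{A note on reduction of tiling problems}, arXiv:2211.07140 (2022).

\bibitem{OAI} OpenAI, \emph{A translational tile with no fully periodic tiling in dimension three}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Rog} H. Rogers, Jr., \emph{Theory of Recursive Functions and Effective Computability}, McGraw-Hill, 1967.

\bibitem{Sze} M. Szegedy, \emph{Algorithms to tile the infinite grid with finite clusters}, Proc. 39th Symposium on Foundations of Computer Science (1998), 137--145.

\bibitem{TZ} H. Tan and Y. Zhang, \emph{Periodic tilings of cardinality twice a prime or nine in arbitrary dimension}, arXiv:2609.26576 (2026).

\bibitem{wang} H. Wang, \emph{Proving theorems by pattern recognition II}, Bell System Tech. J. 40 (1961), 1--41.

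\end{thebibliography}

\end{document}
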